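\documentclass[twoside,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\bh}{\mathbf h}
\newcommand{\bk}{\mathbf k}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}

\begin{document}
\title{Low-lying Zeros of Elliptic Curve $L$-functions over Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the one-level density of the family of all elliptic curves over a number field $F$ for Fourier support in $(-\nu_0,\nu_0)$, where $\nu_0>7/9$ is an absolute constant. Nothing is assumed about zeros. We need only modularity outside finitely many $j$-invariants, so the result is unconditional for every totally real field. Under the Riemann hypothesis for the Hasse--Weil $L$-functions alone, the average analytic rank over $F$ is then less than $25/14$. The earlier bound for a field of degree $d$ was $(9d+1)/2$.
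\end{abstract}
\maketitle

\noindent{\bf Mathematics Subject Classification (2020)}: 11G05, 11G40, 11L05, 11L20, 11M41.

\noindent{\bf Keywords}: one-level density, elliptic curves, number fields, Kloosterman sums.

\section{Introduction and Statements of Results}

Katz and Sarnak \cite{KS} predict that the low zeros in the family of all elliptic curves behave like eigenvalues of large orthogonal matrices. Results towards this are measured by the support allowed for the Fourier transform of the test function. Over $\mathbb Q$, the work of Brumer \cite{Br} and Heath-Brown \cite{HB} on average ranks covers $(-5/9,5/9)$ and $(-2/3,2/3)$ respectively. Young \cite{Y} reached $(-7/9,7/9)$ under the generalized Riemann hypothesis (GRH) for Dirichlet and symmetric square $L$-functions. Baier and Zhao \cite{BZ} obtained $(-7/10,7/10)$ with no hypothesis.

Much less is known over other fields. Assuming modularity and GRH, Phillips \cite{Ph} bounded the average analytic rank over a field of degree $d$ by $(9d+1)/2$, which corresponds to a support shrinking like $1/d$. Level structures are treated in \cite{CJP} and higher moments in \cite{PS}. For algebraic ranks, Bhargava, Shankar and Wang \cite{BSW} have the unconditional bound $1.05$. We extend the theorem of Baier and Zhao to number fields, with a support that is independent of the field and larger than Young's.

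Let $F$ be a number field of degree $d$, and write $|\mathfrak a|$ for the norm of an ideal. For $a,b\in F$ with $\Delta=4a^3+27b^2\ne0$, let $E_{a,b}$ be the curve $y^2=x^3+ax+b$. We write $N_E$ for the norm of the conductor of $E$. If $E$ is modular, as curves with complex multiplication are, then $L(s,E)$ is entire and has a functional equation centred at $s=1$. We consider the condition
\begin{equation}\tag{M}
\text{outside finitely many $j$-invariants, all elliptic curves over $F$ are modular.}
\end{equation}
It holds for every totally real field, by Freitas, Le Hung and Siksek \cite[Theorem 5]{FLS}. A proof for imaginary quadratic fields is announced in \cite{OA}.

Let $\phi$ be an even Schwartz function with $\hat\phi$ compactly supported. For modular $E$ put
\[
D(E;\phi)=\sum_{1+i\gamma}\phi\Bigl(\frac{\gamma\log X}{2\pi}\Bigr),
\]
summed over the non-trivial zeros of $L(s,E)$; the $\gamma$ need not be real. Let $w_\infty\in C_c^\infty((F\otimes\mathbb R)^2)$, and let $w_f$ be a locally constant, compactly supported function of two finite adeles. For instance, $w_f$ may select the integral pairs in any fixed residue classes. Set
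\[
w_X(a,b)=w_\infty\bigl(aX^{-1/(3d)},bX^{-1/(2d)}\bigr)w_f(a,b),\qquad W_X=\sum_{(a,b)\in\F}w_X(a,b),
\]
where $\F$ is the set of pairs for which $E_{a,b}$ is a modular elliptic curve.

\begin{theorem}\label{main}
There is an absolute constant $\nu_0>7/9$ such that, if $F$ satisfies {\rm(M)} and $\hat\phi$ is supported in $(-\nu_0,\nu_0)$, then
\[
\sum_{(a,b)\in\F}w_X(a,b)D(E_{a,b};\phi)=\Bigl(\hat\phi(0)+\frac12\phi(0)\Bigr)W_X+O\Bigl(\frac{X^{5/6}}{\log X}\Bigr).
\]
In particular, this holds unconditionally for every totally real field.
\end{theorem}

For non-negative, non-zero weights, $W_X\asymp X^{5/6}$. The theorem rests on an estimate for the traces
\[
\lambda_{a,b}(\p)=-\sum_{x\bmod\p}\leg{x^3+ax+b}{\p}
\]
which needs no modularity. Here $S$ is the finite set of places chosen in Section 3.

\begin{theorem}\label{primes}
Let $F$ be any number field and $\nu<\nu_0$. There is $\delta>0$ such that, for $P\le X^\nu$ and smooth $V$ supported in $[1,2]$,
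\[
\sum_{\p\notin S}\frac{\log|\p|}{|\p|}V\Bigl(\frac{|\p|}P\Bigr)\sum_{a,b}w_X(a,b)\lambda_{a,b}(\p)\ll X^{5/6-\delta}.
\]
The constant depends on $F$, $\nu$, the weights and bounds for the derivatives of $V$.
\end{theorem}

The naive height of $E_{a,b}$ is $|\mathfrak a|^{-12}\prod_{v\mid\infty}\max(|a|_v^3,|b|_v^2)$, where $\mathfrak a$ is the smallest fractional ideal with $a\in\mathfrak a^4$ and $b\in\mathfrak a^6$. We order isomorphism classes by this height.

\begin{corollary}\label{rank}
Assume {\rm(M)} and GRH for the functions $L(s,E)$. The average analytic rank of the modular elliptic curves over $F$ has upper limit at most $1/2+1/\nu_0<25/14$.
\end{corollary}

\begin{proof}
Let $\mathfrak a$ run over representatives of the ideal classes, and choose a fundamental domain for the units modulo torsion. The curves of height at most $X$ are then represented by the primitive pairs in $\mathfrak a^4\times\mathfrak a^6$ lying in the $(X^{1/(3d)},X^{1/(2d)})$-dilate of a bounded Jordan measurable set. Their number is asymptotic to a volume times a product of local densities; see \cite{Ph}. Curves with $ab\ne0$ occur equally often. The other $O(X^{1/2})$ curves have rank $O(\log X)$.

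Majorize the Jordan set by a smooth $w_\infty$, and let $w_f$ impose primitivity at the primes up to a large bound. Then $W_X$ exceeds the number of pairs by an arbitrarily small proportion. For $\phi\ge0$, GRH bounds the rank by $D(E;\phi)/\phi(0)$. Finally, smoothed Fej\'er kernels make $\hat\phi(0)/\phi(0)$ arbitrarily close to $1/\nu_0$.
\end{proof}

\begin{corollary}
Let $F$ be totally real and assume GRH for the functions $L(s,E)$. The elliptic curves over $F$ whose algebraic and analytic ranks agree and whose Tate--Shafarevich group is finite have lower density greater than $3/28$.
\end{corollary}

\begin{proof}
By Corollary \ref{rank}, the curves of analytic rank at most $1$ have lower density greater than $3/28$. Almost all curves have a prime of multiplicative reduction, as one sees by sieving with finitely many primes. For a modular curve with both properties, the assertion is Zhang's theorem \cite[Theorem A]{Zh}.
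\end{proof}

\section{General Approach}

Let $s_j(\p)$ be the sum of the $j$-th powers of the inverse roots of the Euler factor at $\p$, so that $|s_j(\p)|\le2|\p|^{j/2}$. The explicit formula \cite[Theorem 5.12]{IK} gives
\begin{equation}\label{expl}
D(E;\phi)=\hat\phi(0)\frac{\log N_E}{\log X}-\frac2{\log X}\sum_{j=1}^2\sum_{\p\notin S}\frac{s_j(\p)\log|\p|}{|\p|^j}\hat\phi\Bigl(\frac{j\log|\p|}{\log X}\Bigr)+O\Bigl(\frac1{\log X}\Bigr).
\end{equation}
Here $s_1(\p)=\lambda_{a,b}(\p)$ unless $\p^{12}\mid\Delta$, and $s_2(\p)=\lambda_{a,b}(\p)^2-2|\p|$ unless $\p\mid\Delta$.

Under (M), only $O(X^{1/6})$ pairs in the support of $w_X$ lie outside $\F$. Indeed they lie on finitely many curves $(a,b)=(a_0t^2,b_0t^3)$ with $a_0b_0\ne0$. The next two lemmas are proved in Section 5.

\begin{lemma}\label{cond}
We have
\[
\sum_{\F}|w_X|\Bigl(\bigl|\log(N_E/X)\bigr|+\sum_{\p\notin S,\ \p^2\mid\Delta}\log|\p|\Bigr)\ll X^{5/6}.
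\]
\end{lemma}

\begin{lemma}\label{squares}
For $\p\notin S$ with $|\p|\le X^{2/5}$, we have $\sum_\F w_Xs_2(\p)=-|\p|W_X+O(X^{5/6}+X^{1/2}|\p|)$.
\end{lemma}

We shall have $\nu_0\le0.78$. Sum \eqref{expl} against $w_X$. Lemma \ref{cond} produces the term $\hat\phi(0)W_X$ and lets us replace $s_1$ by $\lambda_{a,b}$. Lemma \ref{squares} and Mertens' theorem produce $\frac12\phi(0)W_X$. Restoring the pairs outside $\F$ in the sum with $j=1$ costs $O(X^{1/6+\nu_0/2})$. A dyadic partition then deduces Theorem \ref{main} from Theorem \ref{primes}.

For Theorem \ref{primes} we begin, as Young \cite{Y} does, with Poisson summation, reciprocity and multiplicative characters. In Section 7, Vaughan's identity and a lattice point count take the place of GRH, and this already gives the range $7/9$. Only terms that are nearly generic obstruct a larger range. In Sections 8 and 9 we turn these into Kloosterman sums with square moduli and bound their mean square.

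\section{Notations}

The value of $\eps>0$ may change from one occurrence to the next. \emph{Negligible} means $O(X^{-100})$. All lengths and conductors are $X^{O(1)}$.

The set $S$ contains the infinite places and those dividing $30\operatorname{disc}F$. We take it so large that the ring $R$ of $S$-integers is principal and that, outside $S$, the weight $w_f$ only imposes integrality. Put $F_S=\prod_{v\in S}F_v$ and $|x|=\prod_{v\in S}|x|_v$, with normalized absolute values. Thus $|x|=\#(R/x)$ for non-zero $x\in R$. Gothic letters now denote ideals of $R$.

Let $e$ be the standard additive character of $F_S$. Then $R$ is a self-dual lattice of covolume $1$, so Poisson summation and the identity $\bar x/y+\bar y/x\equiv1/(xy)\pmod R$ hold as they do over $\mathbb Z$. For coprime $x,y\in R$, the Jacobi symbols satisfy $(\frac xy)=(\frac yx)(x,y)_S$, where $(\cdot,\cdot)_S$ is the product of the Hilbert symbols at $S$.

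For $t>0$, let $[t]\in F_S^\times$ have components $t^{1/d}$ at the infinite places and $1$ at the finite ones, so that $|[t]|=t$. We may write $w_X(a,b)=w(a/[X^{1/3}],b/[X^{1/2}])$ for $a,b\in R$, with $w$ a test function on $F_S^2$.

A \emph{box} is a set $\{|x|_v\le B_v\ (v\in S)\}$, and we call $B=\prod B_v$ its volume. By the pigeonhole principle, a translate of it contains $O(1+B/|z|)$ elements of $zR$, and the box itself contains $O(B/|z|)$ non-zero ones. A box of volume $X^{O(1)}$ contains $O(X^\eps)$ generators of any ideal.

A \emph{shell} $\mathbf x$ is a set $\mathbf x\K$, where $\K\subset F_S^\times$ is a fixed, sufficiently large compact set. By the unit theorem, an ideal of norm $\asymp M$ has at least one and at most $O(1)$ generators in the shell $[M]$.

For non-zero $q\in R$ put $\mathcal G_q=(R/q)^\times\times F_S^\times$. We give $(R/q)^\times$ total mass $1$ and fix a Haar measure on $F_S^\times$. The unitary characters of $\mathcal G_q/R^\times$ are Hecke characters, and their group carries the dual measure. We view them as functions on ideals, vanishing on those not coprime to $q$.

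Given $T_v\ge1$ for $v\in S$, let $\X(q,T)$ be the set of these characters whose local analytic conductor at each $v\in S$ is at most $T_v$, and put
\[
C=|q|\prod_{v\in S}T_v.
\]
By reciprocity, $\chi_k(\m)=(\frac k\m)$ lies in $\X(\rad k,O(1))$. Finally, $\Kl(a,m;c)=\sum_{x\in(R/c)^\times}e((mx+a\bar x)/c)$.

\section{Preliminaries}

\begin{lemma}\label{fe}
Let $\xi\in\X(q,T)$, and let $V$ be smooth and compactly supported in $(0,\infty)$. Up to a negligible error, $\sum_\m\xi(\m)V(|\m|/M)$ is the sum of two parts. The \emph{polar part} is $O(M)$, and is present only if $\xi=|\cdot|^{i\tau}$ with $|\tau|\le X^\eps$. The \emph{regular part} is
\[
\ll M^{1/2}\int_{-\infty}^\infty\Bigl|\sum_{|\n|\le X^\eps C/M}\bar\xi(\n)|\n|^{-1/2+it}\Bigr|\frac{dt}{1+t^2}\ll X^\eps C^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $L^*(s,\xi)=\sum\xi(\m)|\m|^{-s}$. By \cite{Ta}, $L^*(s,\xi)=\Gamma_\xi(s)L^*(1-s,\bar\xi)$, where $\Gamma_\xi$ is the product of the local gamma factors at $S$ and at the primes dividing $q$. This product is holomorphic for $\Re s<1$ and has modulus $1$ on $\Re s=1/2$. On $\Re s=-A$ it is $\ll X^\eps(C(1+|s|)^d)^{A+1/2}$.

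Apply Mellin inversion and move to $\Re s=-A$, collecting the pole. Discard the negligible terms with $|\n|>X^\eps C/M$, and move the others back to $\Re s=1/2$.
\end{proof}

\begin{lemma}\label{mv}
Let $\alpha_\m$ and $\beta_\n$ be bounded by $1$ and supported on norms $\asymp M$ and $\asymp N$ respectively. Let $|q|\asymp Q$ and $\X=\X(q,T)$. Then
\begin{align}
\int_\X\Bigl|\sum\alpha_\m\chi(\m)\Bigr|^2d\chi&\ll(C+M)M,\label{mv1}\\
\int_\X\Bigl|\sum\beta_\n\chi^3(\n)\sum\alpha_\m\chi(\m)\Bigr|^2d\chi&\ll X^\eps CNM\Bigl(1+\frac{NM}C+\frac N{Q^{1/4}}+N\sigma(q)\Bigr).\label{mv2}
\end{align}
Here $\sigma(q)\ge0$ does not depend on the coefficients, and its sum over the ideals $q$ of norm $\asymp Q$ is $O(X^\eps Q^{1/4})$.
\end{lemma}

\begin{proof}
We use Gallagher's device \cite{Ga}. For a small constant $c_0$, let $\mathcal U=\{1\}\times\{|x-1|_v\le c_0/T_v\}\subset\mathcal G_q$. It has measure $\gg1/C$, and every $\chi\in\X$ is close to $1$ on it. Apply Plancherel's theorem to a linear combination of translates of $1_{\mathcal U}$. This bounds the integral in \eqref{mv1} by $O(C)$ times the number of pairs $\m_1\sim\m_2$. The relation $\sim$ means that $\m_1/\m_2$ has a generator $x\equiv1\pmod q$ with $|x-1|_v\ll c_0/T_v$ for all $v\in S$. Given $\m_2$, the number $x-1$ lies in $q\m_2^{-1}$ and in a box of volume $O(|q|/C)$. This proves \eqref{mv1}.

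For \eqref{mv2} we count in the same way the solutions of $\n_1^3\m_1\sim\n_2^3\m_2$. Those with equality number $O(X^\eps NM)$. Fix $\n_1,\n_2$, and choose generators $n_i,m_i$ in the shells $[N]$ and $[M]$. Then $n_1^3m_1=uxn_2^3m_2$ for one of $O(1)$ units $u$.

For each $u$, the pair $(m_1,m_2)$ lies in a submodule of $R^2$ of index $|q|$. It also lies in the region
\[
|m_2|_v\ll|[M]|_v,\qquad|m_1-u(n_2/n_1)^3m_2|_v\ll|[M]|_v/T_v\qquad(v\in S).
\]
The conditions at the finite places define a lattice in $(F\otimes\mathbb R)^2$, and the others define a symmetric convex body. Suppose two solutions are independent over $F$. Multiplying them by an integral basis gives $2d$ independent lattice vectors in a bounded dilate of the body. The number of solutions is then $O(\text{volume}/\text{covolume})=O(M^2/C)$.

Otherwise $\m_1/\m_2$ is constant, and there are $O(M/\ell)$ solutions. Here the height $\ell$ is the larger of the norms of the numerator and denominator of this ratio. Ratios with $\ell>Q^{1/4}$ are acceptable.

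Let $N^2\sigma(q)$ be the sum of $1/\ell$ over all $\n_1,\n_2$ and all ratios $\m_1/\m_2\ne\n_2^3/\n_1^3$ with $\ell\le Q^{1/4}$ that satisfy the relation. Given these data, $x$ has $O(1)$ possible values, all different from $1$. Since $q$ divides the numerator of $x-1$, it has $O(X^\eps)$ possible values. The sum of $1/\ell$ over all ratios with $\ell\le Q^{1/4}$ is $O(Q^{1/4})$, and the lemma follows.
\end{proof}

\begin{lemma}\label{cubic}
For $k,m,n\in R$ with $k\ne0$ and $(m,k)=1$,
\[
\leg mk\sum_{h\in(R/k^2)^\times}e\Bigl(\frac{h^3\bar m-3nh}{k^2}\Bigr)=\leg nk\Kl(n^3,m;k^2).
\]
The right side vanishes when $(m,k)\ne1$.
\end{lemma}

\begin{proof}
Write $h=h_0+kh_1$, sum over $h_1$ and apply Hensel's lemma. The sum becomes $|k|\sum e(-2nh/k^2)$, taken over the units $h$ with $h^2\equiv nm\pmod{k^2}$. It is empty unless $(n,k)=1$ and $(\frac mk)=(\frac nk)$. For $(n,k)=1$, the same argument gives $\Kl(n^3,m;k^2)=|k|\sum e(2y/k^2)$, over the units $y$ with $y^2\equiv n^3m\pmod{k^2}$. Put $y=-nh$.
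\end{proof}

\begin{lemma}\label{pair}
Let $a_1,a_2\in R$, and let $c_1,c_2,r\in R$ be non-zero. Then
\[
\sum_{x_1,x_2}e\Bigl(\frac{a_1\bar x_1}{c_1}-\frac{a_2\bar x_2}{c_2}\Bigr)=e\Bigl(\frac{a_1c_2}{rc_1}+\frac{a_2c_1}{rc_2}\Bigr)\sum_ze\Bigl(-\frac{a_1z+a_2\bar z}r\Bigr).
\]
On the left, $x_i\in(R/c_i)^\times$ and $x_1c_2-x_2c_1\equiv r\pmod{c_1c_2}$. On the right, $z\in(R/r)^\times$, and $(c_2-zc_1)/r$ must lie in $R$ and be coprime to $c_1$.
\end{lemma}

\begin{proof}
Lift the $x_i$ so that $x_1c_2-x_2c_1=r$. Choose $\gamma_i=\left(\begin{smallmatrix}x_i&*\\c_i&y_i\end{smallmatrix}\right)\in SL_2(R)$. Then $\gamma_1^{-1}\gamma_2=\left(\begin{smallmatrix}z&*\\r&z'\end{smallmatrix}\right)$, where
\[
c_2=zc_1+y_1r,\qquad c_1=z'c_2-y_2r,\qquad zz'\equiv1\pmod r.
\]
These relations give the equality of the phases. Conversely, an admissible $z\bmod r$ determines $y_1\bmod c_1$, hence $x_1$, and multiplying the matrices recovers $x_2$.
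\end{proof}

\section{The Conductor and the Squares of Primes}

\begin{proof}[Proof of Lemma \ref{cond}]
Let $v\in S$ and $0<\theta\le1$. Given $a$, the condition $|\Delta/[X]|_v\le\theta$ confines $b$ to two translated boxes of volume $O(\theta^{1/2}X^{1/2})$. Also $X^{-1}\ll|\Delta/[X]|_v\ll1$. Summing over dyadic $\theta$ shows that $\bigl|\log(|\Delta|/X)\bigr|$ is bounded on average.

The conductor exponents at $S$ are bounded. Outside $S$, the exponent equals $v_\p(\Delta)$ when $v_\p(\Delta)\le1$, and is at most $2$ in all cases. It therefore suffices to show that
\[
\sum_\F|w_X|\sum_{z=\pi^j,\ z^2\mid\Delta}\log|\pi|\ll X^{5/6},
\]
where $\pi$ runs over the primes of $R$ up to units.

Given $a$, the condition $z^2\mid\Delta$ puts $b$ in at most two classes modulo $z^2$ if $\pi\nmid a$, and modulo $z$ if $\pi\mid a$. For $|z|\le X^{2/5}$ this leaves
\[
\ll X^{1/3}\bigl(1+X^{1/2}|z|^{-2}\bigr)+\bigl(1+X^{1/3}|\pi|^{-1}\bigr)X^{1/2}|z|^{-1}
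\]
pairs, which is acceptable.

For $|z|>X^{2/5}$, take the generator $z$ in the shell $[|z|]$. Then $s=\Delta/z^2$ has $O(X^{1/5})$ possible values, and $(9b)^2-3sz^2=-12a^3$. For $a\ne0$ this has $O(X^\eps)$ solutions of the relevant size, by the divisor bound in $F(\sqrt{3s})$. Here we use that a field of bounded degree has $(\log X)^{O(1)}$ units of height $X^{O(1)}$. Together with $a=0$, these terms contribute $O(X^{8/15+\eps})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{squares}]
The pairs outside $\F$, and those with $\p\mid a\Delta$, contribute within the error term. For $\p\nmid a$ we have
\[
\sum_{b\bmod\p}\lambda_{a,b}(\p)^2=|\p|\,\#\{x_1^3+ax_1\equiv x_2^3+ax_2\}-|\p|^2=|\p|^2+O(|\p|),
\]
since the conic $x_1^2+x_1x_2+x_2^2=-a$ has $|\p|+O(1)$ points. As $|\p|\le X^{2/5}$, Poisson summation in $b$ replaces $\lambda_{a,b}(\p)^2$ by its mean $|\p|+O(1)$, with a negligible error.
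\end{proof}

\section{Transformation and Splitting of the Sum over Primes}

Put
\[
H=PX^{-1/3},\qquad K=PX^{-1/2},\qquad N=PX^{-2/3},
\]
so that $H^3=PK^2$, $HN=K^2$ and $N^3P=K^4$. For a prime $\pi\in R$, sum over $b$ and then $a$ to get
\[
\sum_{a,b\bmod\pi}\lambda_{a,b}(\pi)e\Bigl(\frac{ah+bk}\pi\Bigr)=-|\pi|^{3/2}\iota(\pi)\leg k\pi e\Bigl(-\frac{h^3\bar k^2}\pi\Bigr),
\]
which is zero if $\pi\mid k$. Here $\iota(\pi)$ is the normalized quadratic Gauss sum. By Weil's product formula \cite{We}, $\iota$ is the restriction of a function of modulus $1$ on $F_S^\times/F_S^{\times2}$.

Choose a test function $\rho$ on $F_S^\times$ with $\sum_{u\in R^\times}\rho(ux)=|x|^{-3/2}V(|x|)$, and put
\[
\Omega(h,k,m)=\iota(m)\rho(m/[P])\,\hat w\bigl([X^{1/3}]h/m,[X^{1/2}]k/m\bigr).
\]
Apply Poisson summation in $a$ and $b$, then reciprocity, and add the higher prime powers. The sum in Theorem \ref{primes} becomes $-X^{5/6}P^{-3/2}(\T+O(X^\eps P^{1/2}HK))$, where
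\begin{equation}\label{T}
\T=\sum_{\substack{h,k,m\in R\\k\ne0,\ (k,m)=1}}\Lambda(m)\leg kme\Bigl(\frac{h^3\bar m}{k^2}\Bigr)e\Bigl(-\frac{h^3}{mk^2}\Bigr)\Omega(h,k,m).
\end{equation}
The error is acceptable for $P\le X^{0.78}$, so we must prove that $\T\ll P^{3/2}X^{-\delta}$.

Up to a negligible error, $|h|_v\le X^\eps|[H]|_v$ and $|k|_v\le X^\eps|[K]|_v$ for all $v\in S$. In particular we may assume $K\ge X^{-\eps}$. A smooth partition of unity divides the range of $k$ into $O(X^\eps)$ shells $\bk$.

Let $g(h,k)$ be the largest divisor of $k$ composed of primes dividing $h$. For a parameter $Y\ge1/2$, let $\T^\sharp$ be the part of $\T$ with $|\bk|>K/Y$ and $|g(h,k)|\le Y$. Let $\T^\flat$ be the rest. Note that $\T^\flat=\T$ when $Y=1/2$.

\begin{proposition}\label{flat}
There is an absolute $\delta_1>0$ such that, for $P\le X^{0.78}$,
\[
\T^\flat\ll X^\eps K^2(HP)^{1/2}Y^{-1/4}+P^{3/2}X^{-\delta_1}.
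\]
\end{proposition}

\begin{proposition}\label{sharp}
There is an absolute $c\ge1$ such that, for $X^{0.77}\le P\le X^{0.78}$, $1\le Y\le X^{1/10}$ and $Z\asymp X^{1/72}$,
\[
\T^\sharp\ll X^\eps Y^c\,\frac{HP}K\Bigl(Z^3NK+\frac{N^9}{K^2Z}+ZN^{7/2}\Bigr)^{1/2}.
\]
\end{proposition}

\begin{proof}[Deduction of Theorem \ref{primes}]
Write $P=X^\vartheta$. Then $K^2(HP)^{1/2}=P^{3/2}X^{\frac32(\vartheta-7/9)}$. At $\vartheta=7/9$, the bound in Proposition \ref{sharp} is $P^{3/2}X^{-1/144+\eps}Y^c$. Take $Y=X^{1/(300c)}$. By continuity of the exponents, there is an absolute $\delta_0\in(0,10^{-3})$ such that both propositions save a power of $X$ for $|\vartheta-7/9|\le\delta_0$. For smaller $\vartheta$, use Proposition \ref{flat} with $Y=1/2$. We may therefore take $\nu_0=7/9+\delta_0$.
\end{proof}

\section{Estimation of $\T^\flat$}

The terms with $h=0$ contribute $O(X^\eps KP)$. Divide the other $h$ smoothly into shells $\bh$, and fix $\bh$ and $\bk$.

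Let $q$ generate the denominator of $h^3/k^2$; we fix one generator for each ideal. Given $k$ and $q\mid k^2$, the relevant $h$, if there are any, are the numbers $d_0h'$ with $(h',q)=1$. Here
\[
v_\p(d_0)=\tfrac13\bigl(2v_\p(k)-v_\p(q)\bigr)\quad(\p\mid q),\qquad v_\p(d_0)=\bigl\lceil\tfrac23v_\p(k)\bigr\rceil\quad(\p\nmid q).
\]
The pair $(k,q)$ determines $g=g(h,k)$, and $\rad g\mid d_0$. Put
\[
H'=|\bh|/|d_0|,\qquad T_v=X^\eps\max\bigl(1,|\bh^3/([P]\bk^2)|_v\bigr).
\]
Since $[H]^3=[P][K]^2$, we have
\begin{equation}\label{Tv}
\max\Bigl(1,\frac{|\bh|^3}{P|\bk|^2}\Bigr)\le\prod_{v\in S}T_v\ll X^\eps\frac{K^2}{|\bk|^2},\qquad C\ll X^\eps K^2.
\end{equation}

\subsection*{Expansion in Hecke characters}
The terms belonging to $(k,q)$ form a sum $\T(k,q)=\sum_{h',m}\Lambda(m)\chi_k(m)\Theta(h',m)$, where $\Theta$ is the function on $\mathcal G_q^2$ given by
\[
\Theta(y,z)=e\Bigl(\frac{uy_q^3\bar z_q}q\Bigr)e\Bigl(-\frac{d_0^3y_S^3}{k^2z_S}\Bigr)W(y_S,z_S).
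\]
Here $u=d_0^3q/k^2$ is coprime to $q$, and $W$ is uniformly smooth on the shells $\bh/d_0$ and $[P]$.

Periodize $\Theta$ over the units and apply Fourier inversion on $(\mathcal G_q/R^\times)^2$. To estimate the coefficient at $(\xi,\chi)$, substitute $z=y^3/x$. Both exponentials then depend on $x$ alone.

The integral over $y$ shows that only $\omega=\xi\chi^3\in\X(1,X^\eps)$ matters. The integral over $x$ is a Gauss sum modulo $q$, of size $O(X^\eps|q|^{-1/2})$, times an integral over $F_S^\times$. After separating the places in $W$ by Mellin inversion, the factor at $v$ is $O(X^\eps T_v^{-1/2})$. This is the bound for Gauss sums if $v$ is finite, and stationary phase if $v$ is infinite. The characters whose conductor at some $v$ exceeds $T_v$ contribute negligibly. Hence
\begin{equation}\label{Tkq}
\T(k,q)\ll X^\eps C^{-1/2}\int_{\X(1,X^\eps)}\int_{\X(q,T)}|\mathcal H(\omega\bar\chi^3)|\,|\Pi(\chi\chi_k)|\,d\chi\,d\omega,
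\end{equation}
where, for a fixed smooth cutoff $V_1$,
\[
\mathcal H(\xi)=\sum_\m\xi(\m)V_1(|\m|/H'),\qquad\Pi(\psi)=\sum_\m\Lambda(\m)\psi(\m)V_1(|\m|/P).
\]
The set of $\omega$ has measure $O(X^\eps)$, so we fix $\omega$. We split $\mathcal H$ by Lemma \ref{fe}.

\subsection*{The polar part}
Here $\chi^3=\omega|\cdot|^{i\tau}$ with $|\tau|\le X^\eps$. These $\chi$ form a set of measure $O(X^\eps)$, and they are tamely ramified outside $S$. Thus $\psi=\chi\chi_k\in\X(\rad k,X^\eps)$. Outside $S$, the character $\psi^3$ is ramified exactly where $k$ has odd valuation.

Write $kR=\mathfrak k_1\mathfrak k_2^2\mathfrak k_3^3$ with $\mathfrak k_1\mathfrak k_2$ squarefree. The formulae for $d_0$ show, prime by prime, that
\[
|q|^{1/2}|d_0|\ge|k|^{2/3}|\mathfrak k_1|^{1/3}|\mathfrak k_2|^{1/6}.
\]
By \eqref{Tv}, $|\bh|\prod T_v^{-1/2}\le P^{1/3}|\bk|^{2/3}$. Therefore
\[
C^{-1/2}H'\ll P^{1/3}|\mathfrak k_1|^{-1/3}|\mathfrak k_2|^{-1/6}.
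\]

Fix $\mathfrak k_2,\mathfrak k_3$, and for each $\mathfrak k_1$ choose the $\psi$ that maximizes $|\Pi(\psi)|$. The quotient of two of these characters is ramified outside $S$ and has conductor $O(X^\eps K^2)$, which is smaller than $P$ by a power of $X$. By Lemma \ref{fe}, its smooth sums of length $P$ are negligible. Duality gives $\sum_{\mathfrak k_1}|\Pi(\psi)|^2\ll X^\eps P^2$. By Cauchy's inequality, the polar parts contribute
\[
\ll X^\eps P^{4/3}\sum_{|\mathfrak k_2^2\mathfrak k_3^3|\ll X^\eps K}|\mathfrak k_2|^{-1/6}\Bigl(\frac K{|\mathfrak k_2^2\mathfrak k_3^3|}\Bigr)^{1/6}\ll X^\eps P^{4/3}K^{5/12}.
\]

\subsection*{The regular part}
Apply Vaughan's identity \cite[Proposition 13.4]{IK} to $\Pi$, with both parameters equal to $P^{1/3}$.

Consider first the terms in which a smooth variable is longer than $X^\eps K^2$. By \eqref{Tv} and Lemma \ref{fe}, they are negligible unless $\chi\chi_k=|\cdot|^{i\tau}$ with $|\tau|\le X^\eps$. The regular part of $\mathcal H$ is $O(X^\eps C^{1/2})$, so they contribute $O(X^\eps KP)$ in total.

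After a dyadic division and Mellin inversion, the other terms are products of two Dirichlet polynomials with coefficients $O(X^\eps)$. Their lengths satisfy
\[
M_1M_2\asymp P,\qquad M_1\ll P^{1/2},\qquad M_2\ll X^\eps K^2+P^{2/3}.
\]
Fix a dyadic range $|q|\asymp Q$, and a dyadic piece of length $N_1\ll X^\eps C/H'$ of the dual sum in Lemma \ref{fe}. Use Cauchy's inequality in \eqref{Tkq}, with \eqref{mv1} for the factor of length $M_2$ and \eqref{mv2} for the other two. Since $H'N_1\ll X^\eps C$, the result is
\[
\ll X^\eps P^{1/2}(C+M_2)^{1/2}\bigl(H'+M_1+CQ^{-1/4}+C\sigma(q)\bigr)^{1/2}.
\]

There are $O(X^\eps|\bk|)$ pairs $(k,q)$, and each $q$ occurs in $O(|\bk|Q^{-1/2})$ of them. Hence $\sum_{k,q}(Q^{-1/4}+\sigma(q))\ll X^\eps|\bk|Q^{-1/4}$. Cauchy's inequality and \eqref{Tv} now give
\[
\sum_{k,q}\bigl(CQ^{-1/4}+C\sigma(q)\bigr)^{1/2}\ll X^\eps(K^2Q^{3/4})^{1/2}\ll X^\eps K^{7/4}.
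\]
We also have $\sum_{k,q}H'^{1/2}\ll X^\eps KH^{1/2}Y^{-1/4}$. This is clear if $|\bk|\le K/Y$. Otherwise $|g|>Y$, and it follows from
\[
\sum_{|g|>Y}|g|^{-1}|\rad g|^{-1/2}\le Y^{-1/4}\sum_g|g|^{-3/4}|\rad g|^{-1/2}\ll Y^{-1/4}.
\]

Altogether,
\[
\T^\flat\ll X^\eps\Bigl(KP^{1/2}(K+P^{1/3})\bigl(H^{1/2}Y^{-1/4}+P^{1/4}+K^{3/4}\bigr)+P^{4/3}K^{5/12}+KP\Bigr).
\]
Apart from $K^2(HP)^{1/2}Y^{-1/4}$, each term is smaller than $P^{3/2}$ by a power of $X$ as long as $\vartheta<11/14$. The critical one is $K^{11/4}P^{1/2}$. As $0.78<11/14$, Proposition \ref{flat} follows.

\section{Transformation of $\T^\sharp$}

Fix a shell $\bk$ with $|\bk|>K/Y$ and an ideal $g$ with $|g|\le Y$. There are $O(X^\eps Y)$ choices.

We add the primes dividing $g$ to $S$. In this section and the next, $S$, $R$, $e$ and $|\cdot|$ refer to the enlarged set. At a new place $v$ we take $[t]_v=1$ and $\bk_v=g$, and we take the local unit group as the component of $\K$. The counting statements of Section 3 remain true up to factors $X^\eps$, by the divisor bound.

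The product of the two exponentials in \eqref{T} is $e(-h^3\bar k^2/m)$, which the enlargement does not change. The condition $g(h,k)=g$ now says that $(h,k)=1$, and that $|h|_v<1$ and $|k|_v=|g|_v$ at the new places. There we also have $|m|_v=1$.

Put $Y_v=X^\eps\max(1,|[K]/\bk|_v)$ at the old places and $Y_v=|g|_v^{-1}$ at the new ones. Then $\prod Y_v\ll X^\eps Y^2$. From now on $c$ denotes various absolute constants, and $A\lesssim B$ means $A\ll X^\eps Y^cB$. We call a function of variables in $F_S$ \emph{tame} if:
\begin{itemize}
\item it is $\lesssim1$, and is supported where each variable satisfies $|x|_v\le Y_v^c$;
\item at each finite $v$ it is invariant under translations of size $Y_v^{-c}$;
\item at each infinite $v$, every differentiation costs $O(Y_v^c)$.
\end{itemize}
Up to negligible errors, Fourier transformation in one variable preserves tameness.

Write $(\frac km)=(\frac mk)(k,m)_S$. Apart from $\Lambda(m)(\frac mk)e(h^3\bar m/k^2)$ and the coprimality conditions, the summand is a tame function of $h/[H]$, $k/[K]$ and $m/[P]$. Apply Poisson summation to $h$ modulo $k^2$, writing the dual variable as $-3n$. By Lemma \ref{cubic}, our part of $\T^\sharp$ becomes
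\[
\frac HK\sum_{m,n,k}\Lambda(m)\,\Xi\Bigl(\frac n{[N]},\frac k{[K]},\frac m{[P]}\Bigr)\leg nk\frac{\Kl(n^3,m;k^2)}{|k|}
\]
with $\Xi$ tame. The term $n=0$ vanishes, because $k$ is not a unit.

Expand $\Xi$ in characters of $F_S^\times$ in the variables $k$ and $m$; the expansion has total mass $\lesssim1$. Divide the $n$ into their $O(X^\eps)$ classes modulo $F_S^{\times2}$. Then $(\frac nk)=(\frac kn)(n,k)_S$, and the last factor depends only on $k$. By Cauchy's inequality in $m$, Proposition \ref{sharp} follows from the theorem of the next section.

\section{A Mean Value Estimate for Kloosterman Sums}

Fix a place $v_0\mid5$ with uniformizer $\varpi$. Choose $j$ so that $Z=|\varpi|_{v_0}^{-j}\asymp X^{1/72}$. The range of $P$ is that of Proposition \ref{sharp}, so that
\begin{equation}\label{sizes}
KZ^2\le N^{7/2},\qquad N^{5/2}\le K^2.
\end{equation}

\begin{theorem}\label{kloos}
Let $\beta_n$ be bounded by $1$ and supported on the non-zero $n$ with $|n|_v\le Y_v^c|[N]|_v$. Let $U(k)$ be a tame function of $k/[K]$ supported in the shell $\bk$. Then
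\[
\sum_{m\in[P]\K}\Bigl|\sum_{n,k}\beta_nU(k)\leg kn\frac{\Kl(n^3,m;k^2)}{|k|}\Bigr|^2\lesssim P\Bigl(Z^3NK+\frac{N^9}{K^2Z}+ZN^{7/2}\Bigr).
\]
\end{theorem}

\begin{proof}
\emph{Step 1: enlarging the sum.} Sort the pairs $(n,k)$ by the class $\mathcal A$ of $n^3/k^4$ in $F_{v_0}^\times/(1+\varpi^j\mathcal O_{v_0})$. There are $O(Z\log X)$ classes.

Let $\mathbf p=[P]\varpi^{-2j}$, with $\varpi$ placed at $v_0$, so that $|\mathbf p|=PZ^2$. Take a Schwartz--Bruhat function $W\ge0$, with $\hat W$ compactly supported, such that $W(m/\mathbf p)\ge1$ on $[P]\K$. Choose a generator of each prime ideal, and let $f$ run over all products of these generators, including $1$. Define
\[
\mathcal V=\sum_f|f|^2\sum_{\mathcal A}\sum_{m\in R}W\Bigl(\frac{mf^4}{\mathbf p}\Bigr)\Bigl|\sum_{(n,fk)\in\mathcal A}\beta_nU(fk)\leg{fk}n\frac{\Kl(n^3,m;k^2)}{|k|}\Bigr|^2.
\]
Keeping only $f=1$ and using Cauchy's inequality, we see that the sum in the theorem is $\lesssim Z\mathcal V$. The other values of $f$ will remove a coprimality condition in Step 3.

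Open the square and the Kloosterman sums, and apply Poisson summation in $m$. The dual variable is the $r$ of Lemma \ref{pair}, with $c_i=k_i^2$ and $a_i=n_i^3$. It comes with the weight
\[
\frac{PZ^2}{|fk_1||fk_2|}\,\hat W\Bigl(-\frac{\mathbf pr}{(fk_1)^2(fk_2)^2}\Bigr).
\]
Thus $|r|_v\le Y_v^c|\mathbf r|_v$, where $\mathbf r=[N^3]\varpi^{2j}$ and $|\mathbf r|=N^3Z^{-2}$.

\smallskip
\emph{Step 2: the terms $r=0$.} Here $k_1=uk_2$ for one of $O(1)$ units $u$. The sum over the $x_i$ is a Ramanujan sum, bounded by $|(D,k_1^2)|$ with $D=n_1^3-u^4n_2^3$. The terms with $D=0$ give $\lesssim PZ^2NK$. For $D\ne0$ we have $\sum_{k_1}|(D,k_1^2)|\lesssim K|f|^{-1}N^{3/2}$, so these terms give $\lesssim PZ^2N^{7/2}/K$. By \eqref{sizes}, the total is $\lesssim PZ^2NK$.

\smallskip
\emph{Step 3: completing the sum over $k_1,k_2$.} Fix $n_1,n_2$ and $r\ne0$. Let $\kappa(k_1,k_2)$ be the sum over $z$ in Lemma \ref{pair}, with the coprimality condition imposed only at the primes dividing $r$. At the other primes, that condition says that $k_1$ and $k_2$ have no common factor.

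The function $\kappa$ is a product of local factors. It is periodic modulo $r$, because if $\p\mid(r,k_i)$ then $k_i\bmod r$ determines $k_i^2\bmod\p r$ locally at $\p$. It is unchanged when $k_1$ and $k_2$ are multiplied by the same unit modulo $r$.

Write $f=f_0f_1$ with $f_0\mid r^\infty$ and $(f_1,r)=1$. Then $l=(l_1,l_2)=f_1(k_1,k_2)$ runs exactly once through all pairs of non-zero elements. So the contribution of $(n_1,n_2,r)$ to $\mathcal V$ is at most
\begin{equation}\label{latt}
PZ^2\sum_{f_0\mid r^\infty}\Bigl|\sum_{l\in R^2}G(l)\Psi(f_0l)\Bigr|,\qquad G(l)=\kappa(l)\leg{l_1}{n_1}\leg{l_2}{n_2}.
\end{equation}
Only $O(X^\eps)$ values of $f_0$ occur. The weight is
\[
\Psi(x_1,x_2)=\frac{U(x_1)\overline{U(x_2)}}{|x_1x_2|}\hat W\Bigl(-\frac{\mathbf pr}{x_1^2x_2^2}\Bigr)e\Bigl(\frac{n_1^3t^2+n_2^3t^{-2}}r\Bigr),\qquad t=\frac{x_2}{x_1},
\]
restricted to $n_1^3t^4/n_2^3\in1+\varpi^j\mathcal O_{v_0}$.

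Let $n_i^*$ be the product of the primes dividing $n_i$ but not $r$. By Poisson summation, the inner sum in \eqref{latt} is
\begin{equation}\label{dual}
|f_0|^{-2}\sum_{b_1,b_2\in R}\hat G(b_1,b_2)\,\hat\Psi\Bigl(\frac{b_1}{f_0rn_1^*},\frac{b_2}{f_0rn_2^*}\Bigr),
\end{equation}
where $\hat G(b_1,b_2)$ is the mean value of $G(l)e\bigl(b_1l_1/(rn_1^*)+b_2l_2/(rn_2^*)\bigr)$.

\smallskip
\emph{Step 4: the transform $\hat\Psi$.} The restriction at $v_0$ gives $\hat\Psi\lesssim1/Z$. Put $B_v=Y_v^c|\mathbf r/r|_v\ge1$. At $v\ne v_0$, the function $\Psi$ is smooth on the scale $|[K]|_v/B_v$. Its frequencies therefore satisfy $|y_i|_v\le Y_v^cB_v/|[K]|_v$, up to a negligible error.

At $v_0$, Hensel's lemma gives $t=t_0(1+s)$ with $|s|_{v_0}\le1/Z$. Here $t_0$ is one of at most four roots of $t_0^4=n_2^3/n_1^3$, and we treat these separately. The phase is stationary at $s=0$:
\[
\frac{n_1^3t^2+n_2^3t^{-2}}r=\frac{n_1^3t_0^2}r\,(2+4s^2+\cdots),\qquad\Bigl|\frac{n_1^3t_0^2}r\Bigr|_{v_0}\le Z^2B_{v_0}.
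\]
Its exponential is thus invariant under changes in $s$ of size $1/(ZB_{v_0})$. Using $x_1$ and $x_2-t_0x_1$ as coordinates, we find that the frequencies satisfy
\[
|y_2|_{v_0}\le Y_{v_0}^cZB_{v_0},\qquad|y_1+t_0y_2|_{v_0}\le Y_{v_0}^cB_{v_0}.
\]

Put $J=|f_0|N^3/(KZ^2)$. We conclude that in \eqref{dual} the variable $b_2$ lies in a box of volume $\lesssim ZJ|n_2^*|$. Given $b_2$, the variable $b_1$ lies in a translate of a box of volume $\lesssim J|n_1^*|$, and in the box itself if $b_2=0$.

\smallskip
\emph{Step 5: the transform $\hat G$.} We claim that
\begin{equation}\label{Ghat}
\hat G(b_1,b_2)\ll X^\eps\varrho(r)\frac{|(b_1,b_2,r)|}{|r|}\prod_{i=1}^2\frac{|(b_i,n_i^*)|^{1/2}}{|n_i^*|^{1/2}},
\end{equation}
where
\[
\varrho(r)=\prod_{\p\mid r}|\p|^{\lfloor v_\p(r)/2\rfloor}\prod_{\p\mid(r,n_1n_2)}|\p|^{1/2}.
\]
At primes not dividing $r$, this is the usual bound for Gauss and Ramanujan sums.

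Let $\p\mid r$, and let the local frequency $y$ have exact denominator $\p^\mu$. If the gcd of $l_1$ and $l_2$ has valuation $i$, the local factor of $\kappa$ vanishes unless $2i\le v_\p(r)$, and is then at most $|\p|^{2i}$. The $l$ divisible by $\p^i$ have density $|\p|^{-2i}$.

Multiplying $l$ by a unit multiplies $G$ by a character modulo $\p$, which is trivial if $\p\nmid n_1n_2$. Average over such units. The average is at most $1$ if $y\cdot l$ is integral. If $y\cdot l$ has denominator $\p$, it is $O(|\p|^{-1})$ for the trivial character and $O(|\p|^{-1/2})$ otherwise. In all other cases it is zero. Among the $l$ divisible by $\p^i$, the first two events have probability at most $|\p|^{i-\mu}$ and $|\p|^{i+1-\mu}$ respectively. Summing over $i$ proves \eqref{Ghat}.

For the zero frequency, the same count bounds each local factor by $v_\p(r)+1$. If $\p\,\|\,r$ and $\p\nmid n_1n_2$, the local factor is a normalized sum of an additive character at $n_1^3t^2+n_2^3\bar t^2$. By Weil's bound it is $O(|\p|^{-1/2})$. Hence
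\begin{equation}\label{G0}
\hat G(0,0)\ll X^\eps|r_1|^{-1/2},
\end{equation}
where $r_1$ is the product of these primes.

\smallskip
\emph{Step 6: summation.} The sum of $|(b,z)|$ over the non-zero $b$ in a box is at most $X^\eps$ times its volume. Over a translate of a box, the sum of $|(b,z)|^{1/2}$ is at most $X^\eps(\text{volume}+|z|^{1/2})$. Treating $b_2\ne0$ and $b_2=0$ separately, we find that the non-zero frequencies in \eqref{dual} give
\[
\lesssim\frac{\varrho(r)}{|f_0|^2|r|}\bigl(NJ^2+N^{1/2}J\bigr)\lesssim\frac{\varrho(r)}{|r|}\,\frac{N^7}{K^2Z^4},
\]
by \eqref{sizes}. An Euler product shows that $\sum_r\varrho(r)/|r|\ll X^\eps$.

By \eqref{G0}, the zero frequency gives $\lesssim Z^{-1}|r_1|^{-1/2}$. Since $r/r_1$ is a powerful number times a divisor of $n_1n_2$, we have $\sum_r|r_1|^{-1/2}\lesssim|\mathbf r|^{1/2}=N^{3/2}/Z$.

Summing \eqref{latt} over the $\lesssim N^2$ pairs $n_1,n_2$ and adding Step 2, we obtain
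\[
\mathcal V\lesssim P\Bigl(Z^2NK+\frac{N^9}{K^2Z^2}+N^{7/2}\Bigr).
\]
Multiplication by $Z$ gives the theorem.
\end{proof}

This proves Proposition \ref{sharp}, and with it Theorems \ref{primes} and \ref{main}.

\section{Notes}

Several devices in Sections 8 and 9 have precedents. Lemma \ref{cubic} is closely related to the Fourier self-duality of $e(x^3/y)$ studied in \cite{EKP}. Lengthening a positive sum to shorten its dual is used in Heath-Brown's quadratic large sieve \cite{HB2}. The division into the classes $\mathcal A$ is in the spirit of Munshi's conductor lowering \cite{Mu}. The sum over $f$ plays the part of the zeta factor that completes a Rankin--Selberg series.

Young \cite{Y} conjectures that over $\mathbb Q$ no restriction on the support is needed. We do not prove this, nor do we reach $(-1,1)$. Our constant $\nu_0$ is effective, but we have not computed it, and it exceeds $7/9$ only slightly. Even with $Y=1$ and the best choice of $Z$, the bound in Proposition \ref{sharp} would be useful only up to $89/114$. Moreover, Cauchy's inequality over the primes leaves the diagonal term $PNK$, which confines this approach to supports below $5/6$.

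\end{document}
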